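\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Crys}{\on{Crys}}
\nc{\Shv}{\on{Shv}}
\nc{\QCoh}{\on{QCoh}}
\nc{\Vect}{\on{Vect}}
\nc{\CAlg}{\on{CAlg}}
\nc{\Sch}{\on{Sch}}
\nc{\Spec}{\on{Spec}}
\nc{\Maps}{\on{Maps}}
\nc{\Hom}{\on{Hom}}
\nc{\Aut}{\on{Aut}}
\nc{\Der}{\on{Der}}
\nc{\Ind}{\on{Ind}}
\nc{\supp}{\on{supp}}
\nc{\td}{\on{tr.deg}}
\nc{\id}{\on{id}}
\nc{\colim}{\operatorname*{colim}}
\nc{\CMaps}{{\mathcal Maps}}
\nc{\dr}{{\on{dR}}}
\nc{\one}{{\mathbf 1}}
\nc{\BA}{{\mathbb A}}
\nc{\BP}{{\mathbb P}}
\nc{\BR}{{\mathbb R}}
\nc{\BC}{{\mathbb C}}
\nc{\CA}{{\mathcal A}}
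\nc{\CB}{{\mathcal B}}
\nc{\CC}{{\mathcal C}}
\nc{\bR}{{\mathbf R}}
\nc{\fm}{{\mathfrak m}}
\nc{\fp}{{\mathfrak p}}

\begin{document}

\title{Crystals, Betti sheaves and the K\"unneth formula}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify the sheaf theories on algebraic varieties that satisfy the categorical
K\"unneth formula and the open-closed decomposition, have enough points, and have a
compact unit on the projective line. The coefficient field is algebraically closed of
characteristic zero. Every such theory is either the theory of crystals, or the theory
of sheaves on the space of points over a local or finite field. This characterizes
D-modules without reference to differential operators, and shows that no enlargement
of $\ell$-adic sheaves in positive characteristic has these properties.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

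\ssec{Crystals among sheaf theories}

\sssec{}
Following Grothendieck and Simpson, Gaitsgory and Rozenblyum \cite{GR} build the theory
of D-modules on the formula $\Crys(Y)=\QCoh(Y_\dr)$. The outcome is a contravariant
functor from schemes in characteristic zero to symmetric monoidal DG categories. Two of
its properties account for much of its use in geometric representation theory.

\medskip

The first is Kashiwara's lemma: $\Crys(Y)$ is glued from the categories attached to a
closed subscheme and to its complement. The second is the categorical K\"unneth formula
$$\Crys(X)\otimes\Crys(Y)\simeq\Crys(X\times Y),$$
which is what allows one to describe continuous functors by kernels.

\sssec{}
These properties rarely occur together. Quasi-coherent sheaves have only the second.
Constructible sheaves, in particular $\ell$-adic ones, have only the first, and much
effort goes into working around this; see \cite{AGKRRV,HRS}.

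\medskip

Over $\BC$, the constructible theory has two enlargements in which the K\"unneth formula
holds: all D-modules, and all sheaves in the analytic topology. Are there others? Is
there one in characteristic $p$, which would be to $\ell$-adic sheaves what arbitrary
D-modules are to regular holonomic ones? We answer these questions for theories in
which a non-zero sheaf has a non-zero stalk.

\ssec{The classification}

\sssec{}
Let $k$ be an arbitrary field, and $\Sch_k$ the category of separated $k$-schemes of
finite type. Let $E$ be an algebraically closed field of characteristic zero. Denote by
$\CAlg$ the $\infty$-category of presentable symmetric monoidal DG categories over $E$,
with continuous symmetric monoidal functors as morphisms. A \emph{point} of
$\CA\in\CAlg$ is a morphism $\CA\to\Vect_K$, where $K$ is a field extension of $E$.

\sssec{}
By a \emph{sheaf theory} we shall mean a functor
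$$D:\Sch_k^{\on{op}}\to\CAlg,\qquad f\mapsto f^\dagger,$$
subject to the following four conditions.

\medskip

\noindent{\bf(K)} We have $D(\Spec k)=\Vect$, and the functors
$D(X)\otimes D(Y)\to D(X\times Y)$ are equivalences.

\medskip

\noindent{\bf(L)} For every closed subscheme $Z\subset Y$ with complement $U$, there are
objects $e_Z,e_U\in D(Y)$ with $e_Z\otimes e_U=0$, such that pullback identifies $D(Z)$
and $D(U)$ with the quotients of $D(Y)$ by the ideals generated by $e_U$ and $e_Z$,
respectively. These objects fit in a fiber sequence of one of the forms
$$(!)\quad e_Z\to\one\to e_U,\qquad\qquad (*)\quad e_U\to\one\to e_Z.$$
The form is the same for all $Z\subset Y$; we call it the \emph{type} of $D$.

\medskip

\noindent{\bf(C)} The unit object of $D(\BP^1)$ is compact.

\medskip

\noindent{\bf(P)} For every $Y$, the points of $D(Y)$ are jointly conservative.

\medskip

We do not assume the existence of further direct images, duality, homotopy invariance,
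a t-structure or compact generation. No relation between $k$ and $E$ is given.

\sssec{}
There are two families of examples. A field homomorphism $\sigma:k\to E$ defines a
theory of type $(!)$,
$$\Crys_\sigma(Y):=\Crys(Y\times_{k,\sigma}\Spec E).$$
Next, let $F$ be a local field (we include $\BR$ and $\BC$) or a finite field. A
homomorphism $\tau:k\to F$ defines a theory of type $(*)$,
$$\Shv_\tau(Y):=\Shv(Y(F)).$$
Here $Y(F)$ carries its natural topology, and we take all $\Vect$-valued sheaves.
Our main result says that this list is complete.

\begin{thm}\label{t:main}
Let $D$ be a sheaf theory.

\smallskip

\noindent{\em(a)} If $D$ is of type $(!)$, then either $D\simeq\Crys_\sigma$ for some
$\sigma:k\to E$, or $D\simeq\Shv_\tau$ for some homomorphism $\tau$ from $k$ to a
finite field.

\smallskip

\noindent{\em(b)} If $D$ is of type $(*)$, then $D\simeq\Shv_\tau$ for some homomorphism
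$\tau$ from $k$ to a local or finite field.

\smallskip

\noindent{\em(c)} The two families are disjoint. The theory $\Crys_\sigma$ determines
$\sigma$, and $\Shv_\tau$ determines $F$ as a topological $k$-algebra.
\end{thm}

One can view this as an Ostrowski theorem for sheaf theories, in which crystals are
the only entry that does not come from a locally compact field.

\sssec{}
Call $D$ \emph{connected} if the unit of $D(\BP^1)$ is indecomposable. This holds
whenever $H^0(\BP^1)$, computed in $D$, is one-dimensional. Since $\BP^1(F)$ is
connected only for $F=\BR$ and $F=\BC$, we obtain:

\begin{cor}\label{c:main}\hfill

\smallskip

\noindent{\em(a)} The connected sheaf theories are $\Crys_\sigma$,
$Y\mapsto\Shv(Y(\BR))$ and $Y\mapsto\Shv(Y(\BC))$, for embeddings of $k$ into $E$,
$\BR$ and $\BC$, respectively.

\smallskip

\noindent{\em(b)} Every connected sheaf theory of type $(!)$ is a theory of crystals.

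\smallskip

\noindent{\em(c)} If $\on{char}k>0$, there is no connected sheaf theory. In particular,
constructible $\overline{\mathbb Q}_\ell$-complexes on $k$-schemes do not embed in a
sheaf theory by fully faithful monoidal functors.
\end{cor}

\sssec{}
Let us comment on the hypotheses. Without (C), one could take $\prod_{Y(F)}\Vect$ for
any infinite field $F\supset k$. Condition (P) holds as soon as each $D(Y)$ has a
conservative morphism to $\QCoh$ of a disjoint union of Noetherian schemes, as happens
for crystals. We do not know whether (P) follows from the other three conditions.

\medskip

The theorem concerns theories whose value on $\Spec k$ is $\Vect$. It says nothing
about theories that are linear over an analytic ring or over a category of motives.

\ssec{Relation to earlier work}

\sssec{}
Our starting point is that a theory with the K\"unneth formula is determined by a ring
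object, its value on $\BA^1$. This is the principle of \emph{ring stacks}, due to
Simpson, Drinfeld and Bhatt--Lurie; see \cite[Lecture X]{Sch}, where the de Rham and
Betti stacks are the basic examples.

\medskip

Following a proposal of Scholze, Aoki \cite{Ao3} relates ring stacks to a universal
$2$-category of motives. Lahoti and Manam \cite{LM} study how the known examples sit in
the moduli of all ring stacks. Bunke and Volpe \cite{BV} characterize sheaves among
six-functor formalisms on locally compact spaces; there the topology is part of the
input. We know of no earlier classification over a field, and of no earlier
characterization of crystals of this kind.

\sssec{}
Several tools are borrowed. Lemma~\ref{l:support} is known: see Rovinsky \cite{Ro}, or
elimination of imaginaries in algebraically closed fields. Theorem~\ref{t:field} is
modeled on the results of Poizat and Hrushovski about fields interpreted in an
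algebraically closed field \cite{Po}. The passage from idempotents to sheaves is Aoki's
adjunction \cite{Ao1}. Lemma~\ref{l:approx} is a form of the approximation by
trace-class maps of Clausen--Scholze and Efimov, and the link between rigid categories
and compact Hausdorff spaces is developed in \cite{Ao2}. We include proofs of the
versions that we need.

\ssec{Contents}

\sssec{}
In Section 1 we attach to $D$ a ring-valued functor $\bR$, whose values on fields are
fields.

\sssec{}
Section 2 is about fields only. Let $\Omega$ be a universal domain over $E$. We show
that a field with a non-trivial action of $\Aut(\Omega/E)$, whose elements depend on a
bounded number of parameters, is $\Omega$ itself.

\sssec{}
In Section 3 we treat type $(!)$. Compactness of the diagonal bounds the number of
parameters, so Section 2 applies to $\bR(\Omega)$. We then promote the isomorphism
$\bR(\Omega)\simeq\Omega$ to an equivalence with crystals.

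\sssec{}
In Section 4 we treat type $(*)$. Here points have no parameters, but they carry a
topology, for which $\bR(E)$ is a locally compact field. Godement resolutions then
identify the category.

\sssec{}
In Section 5 we prove the uniqueness assertion.

\ssec{Conventions and notation}

\sssec{}
For DG categories we follow \cite{GR}, with $E$ as the ground field. We write
$\CMaps(M,N)\in\Vect$ for the complex of maps, $\Gamma(M)=\CMaps(\one,M)$, and
$M^\vee$ for the internal Hom from $M$ to $\one$. Rings are discrete commutative
$E$-algebras, and $R\on{-mod}$ is the unbounded derived category.

\sssec{}
We use the following facts without further comment. The functor $R\mapsto R\on{-mod}$
satisfies faithfully flat descent. For Noetherian $R$, the fibers at the residue fields
are jointly conservative on $R\on{-mod}$ \cite{Ne}. Subfields that are algebraically
independent over an algebraically closed field are linearly disjoint over it.

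\section{The ring attached to a sheaf theory}

In this section we use only (K) and (L). We show that the functor of points of $D(Y)$
takes values in sets, and that $D$ can be recovered from its value on $\BA^1$.

\ssec{Idempotents}

\sssec{}
An \emph{idempotent triangle} in $\CA\in\CAlg$ is a fiber sequence $a\to\one\to b$ with
$a\otimes b=0$. We recall its formal properties; see \cite[Sect. 4.8.2]{Lu2} and
\cite[Sects. 2 and 3]{Ao1}.

\medskip

The object $b$ is a commutative algebra, and $a$ is a cocommutative coalgebra.
Idempotent triangles form a small poset. Two of them coincide if
$a\otimes b'=0=a'\otimes b$.

\medskip

Let $e$ be one of $a,b$, and $e'$ the other. The quotient $\CA/e'$ by the ideal
generated by $e'$ is an object of $\CAlg$, equivalent to the subcategory
$e\otimes\CA$. The inclusion of this subcategory is left adjoint to the quotient
functor if $e=a$, and right adjoint if $e=b$. The space $\Maps(\CA/e',\CB)$ is the
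union of those components of $\Maps(\CA,\CB)$ that kill $e'$. In particular, such
quotients are stable under base change in $\CAlg$.

\sssec{}\label{sss:triangles}
Taking $Y=\emptyset$ in (L), we see that $D(\emptyset)=0$.

\medskip

Let $f:Y'\to Y$ be a morphism, and let $Z',U'$ be the preimages of $Z,U$. The object
$f^\dagger e_U$ vanishes on $Z'$, and $f^\dagger e_Z$ vanishes on $U'$. Thus
$f^\dagger e_U\otimes e_{Z'}=0=f^\dagger e_Z\otimes e_{U'}$. So $f^\dagger$ carries
the triangle of $Z$ to the triangle of $Z'$. For the same reason, a morphism between
two theories of the same type preserves the triangles.

\medskip

In particular, $e_Z\otimes e_{Z'}=0$ for disjoint closed subschemes $Z,Z'\subset Y$.
The resulting Mayer--Vietoris square shows that $D$ is a Zariski sheaf. Hence $D$ is
the right Kan extension of its restriction to affine schemes.

\ssec{The functor of points}

\sssec{}
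For $\CA\in\CAlg$ and a ring $R$, put
$$Y_D(\CA):=\Maps_{\CAlg}(D(Y),\CA),\qquad Y_D(R):=Y_D(R\on{-mod}).$$
Let $e_\Delta,e_{\neq}\in D(Y)\otimes D(Y)$ be the idempotents of the diagonal and of
its complement. A pair $x,y\in Y_D(\CA)$ defines a morphism
$(x,y):D(Y)\otimes D(Y)\to\CA$.

\begin{lem}\label{l:points}\hfill

\smallskip

\noindent{\em(a)} The space $Y_D(\CA)$ is a set, and $x=y$ if and only if
$(x,y)(e_{\neq})=0$. Hence equality can be tested on any conservative family of points
of $\CA$.

\smallskip

\noindent{\em(b)} The functor $Y\mapsto Y_D(\CA)$ preserves finite limits.

\smallskip

\noindent{\em(c)} The functor $R\mapsto Y_D(R)$ satisfies faithfully flat descent.

\smallskip

\noindent{\em(d)} For a field $K$ we have $Y_D(K)=Z_D(K)\sqcup U_D(K)$.
\end{lem}

\begin{proof}
By (K), the functor in (b) preserves finite products. By (L), it takes a closed
embedding to the inclusion of a union of components. Applying this to the diagonal, we
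obtain (a). By Sect.~\ref{sss:triangles}, these inclusions are compatible with
preimages. So equalizers are preserved, which gives (b).

\medskip

Point (c) follows from descent for modules. Point (d) holds because in an idempotent
triangle in $\Vect_K$, exactly one of $a,b$ is zero.
\end{proof}

\sssec{}
Set $\bR:=\BA^1_D$. By Lemma~\ref{l:points}(b), this is a functor with values in
commutative $k$-algebras, and for affine $Y=\Spec A$ we have
\begin{equation}\label{e:affine}
Y_D(\CA)=\Hom_{k\on{-alg}}(A,\bR(\CA)).
\end{equation}
Let $K$ be a field. Applying Lemma~\ref{l:points}(d) to $0\in\BA^1$ and to
$\infty\in\BP^1$, we see that \emph{$\bR(K)$ is a field}, and that
$\BP^1_D(K)=\bR(K)\sqcup\{\infty\}$.

\sssec{}\label{sss:delta}
For $y\in Y_D(E)$, put $\delta_y:=(y\otimes\id)(e_\Delta)\in D(Y)$. The morphism
$y:D(Y)\to\Vect$ is the base change of $\Delta^\dagger$ along $y\otimes\id$. Hence it
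is a quotient functor, which identifies $\delta_y\otimes D(Y)$ with $\Vect$.

\medskip

For $z\in Y_D(K)$, the object $z(\delta_y)$ is $K$ if $z$ is the image of $y$, and is
zero otherwise.

\ssec{Comparing two theories}

\sssec{}
Let $D$ and $D'$ be two theories, with rings $\bR$ and $\bR'$. A morphism
$\varphi:D(\BA^1)\to D'(\BA^1)$ induces a map $\varphi^*:\bR'\to\bR$.

\begin{lem}\label{l:compare}
Suppose that $\varphi^*$ respects the constants from $k$. Suppose also that it respects
sums and products for the pairs in some conservative family of points of $D'(\BA^2)$.
Then $\varphi$ extends to a morphism of theories $D\to D'$, which is an isomorphism if
$\varphi$ is.
\end{lem}

\begin{proof}
Compatibility with addition or multiplication is an equality between two elements of
$\bR(D'(\BA^2))$. It holds by Lemma~\ref{l:points}(a). So $\varphi^*$ is a map of
$k$-algebras.

\medskip

By \eqref{e:affine}, we obtain maps of set-valued functors $Y_{D'}\to Y_D$, natural in
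the affine scheme $Y$. Yoneda's lemma turns them into a morphism $D\to D'$ on affine
schemes. It extends to $\Sch_k$ by Sect.~\ref{sss:triangles}.
\end{proof}

\ssec{The examples}

\sssec{}
For $\Crys_\sigma$, condition (K) is recalled in \cite[Sect. 5]{DG}, and (L) is
Kashiwara's lemma \cite[Sect. 2.5]{GR}. The unit on $\BP^1$ is a coherent D-module, so
it is compact. The forgetful functor $\Crys(Y)\to\QCoh(Y)$ is symmetric monoidal and
conservative \cite[Sect. 2.2]{GR}, which gives (P).

\sssec{}
For $\Shv_\tau$, the spaces $Y(F)$ are locally compact, metrizable and of finite
covering dimension. Hence the K\"unneth formula holds, stalks are conservative, and
$\Shv(Y(F))$ is the derived category of sheaves of vector spaces; see
\cite[Sects. 7.2 and 7.3]{Lu1}. Condition (L) is the usual recollement. Condition (C)
holds because $\BP^1(F)$ is compact.

\section{Fields acted on by the automorphisms of a universal domain}

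This section does not involve sheaves. Its goal is Theorem~\ref{t:field}, which is the
source of the algebraic structure in the case of crystals.

\ssec{Fields of definition}

\sssec{}
Fix an algebraically closed extension $\Omega$ of $E$ of infinite transcendence degree.
By a \emph{small} field we mean a subfield $E\subset K\subset\Omega$ of finite
transcendence degree over $E$. Put $G_K=\Aut(\Omega/K)$ and $G=G_E$. Any
$E$-isomorphism between small fields extends to an element of $G$.

\medskip

Let $y$ be an element of a $G$-set. A \emph{support} of $y$ is an algebraically closed
small field $L$ such that $G_L$ fixes $y$.

\begin{lem}\label{l:support}
If $y$ has a support, then it has a smallest one, $L(y)$.
\end{lem}

\begin{proof}
Let $H$ be the stabilizer of $y$, and $L$ a support of minimal transcendence degree. We
first show that $H$ preserves $L$.

\medskip

Choose $g\in H$ for which $r=\td(L\cdot gL/L)$ is maximal, and put $L'=gL$. Choose
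$h\in G_L$ such that $L''=hL'$ is independent from $L'$ over $L$. Both $L'$ and $L''$
are supports. We have $\td(LL'L''/LL')=r$. Since $g^{-1}hg\in H$, maximality gives
$\td(L'L''/L')\leq r$. Thus a transcendence basis $v$ of $L''$ over $E$ has
transcendence degree $r$ over each of $L$, $L'$ and $LL'$.

\medskip

The locus of $v$ over the algebraic closure of $LL'$ is therefore defined over $L$ and
over $L'$. So it is defined over $L_0=L\cap L'$. We have $L_0\subset L''$, and we
conclude that $L$ and $L''$ are independent over $L_0$.

\medskip

Let $u\in G_{L_0}$. Moving $L''$ by an element of $G_L$, we obtain a support
$M\supset L_0$ that is independent from $L\cdot uL$ over $L_0$. By linear
disjointness, there is $u'\in G_M$ that agrees with $u$ on $L$. Hence $uy=u'y=y$. So
$L_0$ is a support. By minimality $L_0=L$, which means that $r=0$.

\medskip

Now let $L_1$ be any support. Then $G_{L_1}$ preserves $L$. An element of $\Omega$
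outside $L_1$ can be moved out of $L$ by $G_{L_1}$. Therefore $L\subset L_1$.
\end{proof}

\sssec{}
We set $\dim y:=\td(L(y)/E)$. Note that $L(gy)=gL(y)$.

\medskip

If $y$ has a finite orbit under $G_K$, for a small field $K$, then $L(y)$ is algebraic
over $K$. Indeed, otherwise $L(y)$ would have infinitely many conjugates under $G_K$.

\ssec{Rigidity}

\begin{thm}\label{t:field}
Let $F$ be a field on which $G$ acts non-trivially by automorphisms. Assume that every
element of $F$ has a support, and that the function $\dim$ is bounded on $F$. Then
there is a $G$-equivariant isomorphism of fields $F\simeq\Omega$.
\end{thm}

The proof occupies the rest of this section. We let $F$ act on the tangent space at a
generic element, and then take an eigenvalue.

\sssec{}
Let $d>0$ be the maximum of $\dim$. Call $x\in F$ \emph{generic} if $\dim x=d$. For
$x\in F$ put $V_x=\Der_E(L(x),\Omega)$, a vector space over $\Omega$ of dimension
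$\dim x$. For a derivation $\partial$ of $\Omega$ over $E$, let $\partial_x\in V_x$ be
its restriction. We say that $\partial$ \emph{kills} $x$ if $\partial_x=0$.

\medskip

Let $B$ be an algebraically closed small field, and $F_B\subset F$ the subfield fixed
by $G_B$. Suppose that $w$ lies in the subfield generated by $F_B$ and
$x_1,\dots,x_n$. Then $L(w)$ is algebraic over $B\cdot L(x_1)\cdots L(x_n)$. So for
$\partial\in\Der_B(\Omega)$, the vector $\partial_w$ is a linear function of the
$\partial_{x_i}$. In particular, the elements killed by $\partial$ form a subfield
containing $F_B$.

\medskip

Call a finite family of generic elements $x_i$ \emph{$B$-free} if the fields $B$ and
$L(x_i)$ are algebraically independent over $E$. In this case
$\Der_B(\Omega)\to\bigoplus_iV_{x_i}$ is surjective, since we are in characteristic
zero. Any $B$-free family can be enlarged by conjugating a generic element.

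\sssec{Step 1}
Let $(x_1,\dots,x_n,y)$ be $B$-free, let $a_i\in F_B$, and put $w=y-\sum a_ix_i$.
Consider the linear map
$$V_{x_1}\oplus\dots\oplus V_{x_n}\oplus V_y\to V_w$$
that computes $\partial_w$ for $\partial\in\Der_B(\Omega)$. It is injective on $V_y$,
because a derivation that kills $w$ and all the $x_i$ also kills $y$. Since
$\dim V_w\leq d=\dim V_y$, its kernel is the graph of a linear map
$\bigoplus V_{x_i}\to V_y$.

\medskip

For $n=1$, denote this map by $\rho_{xy}(a):V_x\to V_y$. It does not change when $B$ is
enlarged, as long as $(x,y)$ remains free. For general $n$, consider the derivations
that kill all but one of the $x_i$. We find that
\begin{equation}\label{e:graph}
\partial\text{ kills }y-\sum a_ix_i\quad\Leftrightarrow\quad
\partial_y=\sum\rho_{x_iy}(a_i)\,\partial_{x_i}.
\end{equation}

\sssec{Step 2}
Let $(x,y,z)$ be $B$-free and $a,b\in F_B$. The identity $z-abx=(z-by)+b(y-ax)$ gives
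\begin{equation}\label{e:mult}
\rho_{yz}(b)\,\rho_{xy}(a)=\rho_{xz}(ab).
\end{equation}
Also, $\rho_{yx}(1)$ is inverse to $\rho_{xy}(1)$.

\medskip

Next, let $(x,u,v,y)$ be $B$-free. A derivation in $\Der_B(\Omega)$ that kills $u-ax$,
$v-bx$ and $y-u-v$ also kills $y-(a+b)x$. By \eqref{e:graph} and \eqref{e:mult},
\begin{equation}\label{e:add}
\rho_{xy}(a+b)=\rho_{uy}(1)\rho_{xu}(a)+\rho_{vy}(1)\rho_{xv}(b)
=\rho_{xy}(a)+\rho_{xy}(b).
\end{equation}

\sssec{Step 3}
Take a $B$-free family with at least three members. By \eqref{e:mult}, the maps
$\rho_{xy}(1)$ identify all the spaces $V_x$ with a single space $V$ of dimension $d$.
Under these identifications, all the maps $\rho_{xy}(a)$ become a single endomorphism
$\rho(a)$. By \eqref{e:mult} and \eqref{e:add}, we obtain a ring homomorphism
$$\rho:F_B\to\on{End}_\Omega(V).$$

Any two free families can be compared with a third one that is independent from both.
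Hence the characteristic polynomial $P_a\in\Omega[t]$ of $\rho(a)$ depends only on
$a\in F$. By transport of structure, $P_{ga}=g(P_a)$ for $g\in G$.

\sssec{Step 4}
We claim that any $\lambda\in\Omega$ is a root of $P_a$ for at most $d$ elements
$a\in F$. Indeed, any $d+1$ such elements lie in some $F_B$. The commuting operators
$\rho(F_B)$ can be put in triangular form simultaneously. Their diagonal entries are
ring homomorphisms $\chi_1,\dots,\chi_d:F_B\to\Omega$. These are injective, as $F_B$ is
a field. So each of them takes the value $\lambda$ at most once.

\medskip

Let $a$ be generic, and let $\lambda$ be a root of $P_a$. By the claim, the orbit of
$a$ under $G_{E(\lambda)}$ is finite. Hence $L(a)$ is algebraic over $E(\lambda)$. It
follows that $d=1$ and that $\lambda$ is transcendental over $E$.

\medskip

Thus $\rho$ is a $G$-equivariant field homomorphism $F\to\Omega$. Its image contains
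one transcendental element, and hence all of them. These generate $\Omega$. \qed

\section{Theories of type $(!)$}\label{s:shriek}

In this section $D$ is a sheaf theory of type $(!)$, and $\CC=D(\BP^1)$. We prove
Theorem~\ref{t:main}(a).

\ssec{Points over fields}

\begin{lem}\label{l:descend}\hfill

\smallskip

\noindent{\em(a)} For a field $K\supset E$, every element of $Y_D(K)$ comes from a
subfield that is finitely generated over $E$.

\smallskip

\noindent{\em(b)} For a small field $K$ we have $Y_D(K)=Y_D(\Omega)^{G_K}$.
\end{lem}

\begin{proof}
Let $y\in Y_D(K)$, and let $y_1,y_2$ be its two pullbacks to $K\otimes_EK$. Since $D$
is of type $(!)$, the object $b=(y_1,y_2)(e_{\neq})$ is an \emph{algebra} over
$K\otimes_EK$. Its base change to $K$ is zero.

\medskip

Now $K$ is the filtered colimit of the rings $K\otimes_{K'}K$, over the finitely
generated subfields $K'$. So the unit of $b$ already vanishes over one of these rings.
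Then $y_1=y_2$ over $K\otimes_{K'}K$, and $y$ descends to $K'$. This proves (a).

\medskip

Let $y\in Y_D(\Omega)$ be fixed by $G_K$. By (a), it comes from a finitely generated
extension $K'$ of $K$. Each residue field of the Noetherian ring $K'\otimes_KK'$ embeds
in $\Omega$ over the first copy of $K'$. The resulting embedding of the second copy
extends to an element of $G_K$. So the two pullbacks of $y$ agree at every residue
field. They are equal by Lemma~\ref{l:points}(a), and $y$ descends to $K$.
\end{proof}

In particular, every element of $Y_D(\Omega)$ has a support.

\ssec{The bound on dimension}

\begin{prop}\label{p:bound}
The function $\dim$ is bounded on $\BP^1_D(\Omega)$.
\end{prop}

\sssec{Step 1}
The functor $\Delta^\dagger:\CC\otimes\CC\to\CC$ is continuous, and its left adjoint
takes $\one$ to $e_\Delta$. By (C), the object $e_\Delta$ is compact.

\medskip

For a large regular cardinal $\kappa$, the category $\CC\otimes\CC$ is a localization
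of $\Ind(\CC^\kappa)\otimes\Ind(\CC^\kappa)$, where $\CC^\kappa$ consists of the
$\kappa$-compact objects. So each object of $\CC\otimes\CC$ is a filtered colimit of
finite extensions of objects of the form $M\boxtimes M'$. Hence, for some $n$, the
object $e_\Delta$ is a retract of an $n$-step extension of such objects. We will show
that $\dim y<n$ for all $y$.

\sssec{Step 2}
Let $d=\dim y$. By Lemma~\ref{l:descend}, the point $y$ comes from a finitely generated
field $K\subset L(y)$, necessarily of transcendence degree $d$. Let $\fm$ be the ideal
of the diagonal in $K\otimes_EK$, and $R$ the localization at $\fm$. This is a regular
local ring of dimension $d$. Let $y_1,y_2\in\BP^1_D(R)$ be the two pullbacks of $y$.

\medskip

Suppose that $y_1=y_2$ at the residue field of a prime $\fp\subset K\otimes_EK$. As in
the proof of Lemma~\ref{l:descend}, this prime is the kernel of a map
$s\otimes t\mapsto s\cdot g(t)$, for some $g\in G$ that fixes $y$. Then
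$gK\subset L(y)$ is algebraic over $K$, so $\fp$ is maximal.

\medskip

Consider the idempotent triangle $a\to R\to b$, where $a=(y_1,y_2)(e_\Delta)$. We have
just seen that $a$ has zero fibers at all non-maximal primes of $R$. The fiber of $b$
at $\fm$ is zero. Therefore
$$a\simeq R\Gamma_\fm(a)\simeq R\Gamma_\fm(R)\simeq H[-d],\qquad H:=H^d_\fm(R).$$
Since $\on{Tor}^R_d(H,R/\fm)\neq0$, the module $H$ has projective dimension at least
$d$.

\sssec{Step 3}
The functor $(y_1,y_2)$ takes $M\boxtimes M'$ to the localization of
$y(M)\otimes_Ey(M')$. This is a direct sum of shifts of $R$, because $K$ is a field. A
map out of such a sum is zero if it is zero on cohomology. By Step 1 and induction on
$n$, a composition of $n$ maps starting at $H$ is zero whenever each of them is zero
on cohomology.

\medskip

On the other hand, let $H_i$ be the syzygies in a free resolution of $H$. The
connecting maps
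$$H\to H_1[1]\to\dots\to H_d[d]$$
are zero on cohomology. Their composition is non-zero, since $H$ has projective
dimension at least $d$. Hence $d<n$. \qed

\ssec{The constant case}

\sssec{}
Suppose that $G$ acts trivially on $\bR(\Omega)$, and put $F=\bR(E)$. By
Lemma~\ref{l:descend}, every point of $\CC$ comes from $F\sqcup\{\infty\}$. By
Sect.~\ref{sss:delta} and (P), the map $\bigoplus_y\delta_y\to\one$ is an isomorphism.
Since $\one$ is compact, $F$ is finite.

\medskip

Thus $\CC$ is the product of copies of $\Vect$ indexed by its points, and
$D(\BA^1)\simeq\Shv(F)$. Lemma~\ref{l:compare} gives $D\simeq\Shv_\tau$, where
$\tau:k\to F$ is the structure map.

\ssec{The functor to crystals}

\sssec{}\label{sss:theta}
From now on the action of $G$ on $\bR(\Omega)$ is non-trivial. By
Proposition~\ref{p:bound} and Theorem~\ref{t:field}, there is an equivariant
isomorphism $\Omega\simeq\bR(\Omega)$. By Lemma~\ref{l:descend}, it induces
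isomorphisms
$$\theta_K:K\to\bR(K),$$
natural in the field $K\supset E$. We define $\sigma$ as the composition
$k\to\bR(E)\simeq E$.

\begin{lem}\label{l:extend}
Let $R$ be a finitely generated $E$-algebra and $f\in R$. There is a unique element
$\theta(f)\in\bR(R)$ whose value at each residue field $K$ of $R$ is $\theta_K(f)$.
\end{lem}

\begin{proof}
Uniqueness follows from Lemma~\ref{l:points}(a). For existence, it is enough to treat
$R=E[t]$ and $f=t$. Consider the map
$$E[t]\to R':=E(t_1)\otimes_EE(t_2),\qquad t\mapsto t_1+t_2.$$
It is flat. It is faithfully flat, because any element of a field over $E$ becomes a
sum of two transcendental elements in some extension.

\medskip

The element $\theta_{E(t_1)}(t_1)+\theta_{E(t_2)}(t_2)\in\bR(R')$ takes the value
$\theta_K(t)$ at every residue field $K$ of $R'$. So its two pullbacks to
$R'\otimes_{E[t]}R'$ agree at all residue fields. This ring is Noetherian, so the two
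pullbacks are equal. Hence our element descends to $E[t]$.
\end{proof}

\sssec{}
By uniqueness, $\theta(f)$ is natural in $R$, and depends only on the image of $f$ in
the reduced ring $R_{\on{red}}=\BA^1_\dr(R)$. According to \cite[Sect. 2.2]{GR},
$$\Crys(\BA^1_E)=\lim_{\Spec R\to\BA^1_\dr}R\on{-mod},$$
where it suffices to use classical affine schemes of finite type. Since the $\bR(R)$
are sets, the elements $\theta(f)$ assemble to a morphism
$$\varphi:D(\BA^1)\to\Crys(\BA^1_E).$$

The composition of $\varphi$ with the fiber at $c\in\BA^1(K)$ is $\theta_K(c)$. Such
fibers form a conservative family on $\Crys(\BA^2_E)$ as well. So
Lemma~\ref{l:compare} extends $\varphi$ to a morphism of theories
$$\Phi:D\to\Crys_\sigma.$$

\ssec{End of the proof}

\sssec{}
Put $\CC'=\Crys(\BP^1_E)$. It is enough to prove that $\Phi:\CC\to\CC'$ is an
equivalence. Indeed, the same then holds for $\BA^1$ by (L), and
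Lemma~\ref{l:compare} applies.

\medskip

Since each $\theta_K$ is surjective, every point of $\CC$ factors through $\Phi$. By
(P), the functor $\Phi$ is conservative. It remains to show that it has a fully
faithful left adjoint.

\sssec{}
Let $p$ be the projection of $\BP^1_E$ to the point. As $p$ is proper, the functor
$p^\dagger:\Vect\to\CC'$ has a left adjoint $p_*$. Write $\Phi$ as the composition
$$\CC\xrightarrow{\id\otimes p^\dagger}\CC\otimes\CC'\xrightarrow{\ \mu\ }\CC',
\qquad\mu(M\boxtimes N)=\Phi(M)\otimes N.$$
The morphism $\mu$ is the base change of $\Delta^\dagger$ along $\id\otimes\Phi$. So it
is a quotient functor, with left adjoint
$N\mapsto(\id\otimes\Phi)(e_\Delta)\otimes(\one\boxtimes N)$. Therefore $\Phi$ has the
left adjoint
$$\Psi(N)=(\id\otimes p_*)\bigl((\id\otimes\Phi)(e_\Delta)\otimes(\one\boxtimes N)\bigr).$$

By Sect.~\ref{sss:triangles}, the object $(\Phi\otimes\Phi)(e_\Delta)$ is the
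idempotent $e'_\Delta$ of the diagonal in $\CC'\otimes\CC'$. Hence
$$\Phi\Psi(N)\simeq(\id\otimes p_*)\bigl(e'_\Delta\otimes(\one\boxtimes N)\bigr).$$
The right-hand side is the formula for $\Psi$ in the case when $\Phi$ is the identity of
$\CC'$. So $\Phi\Psi\simeq\id$.

\medskip

Transport the monad structure along this isomorphism, in the homotopy category. The
unit becomes a left-invertible endomorphism of the identity functor. Such endomorphisms
commute with each other, so the unit is invertible. Thus $\Psi$ is fully faithful, and
Theorem~\ref{t:main}(a) is proved. \qed

\section{Theories of type $(*)$}

In this section $D$ is a sheaf theory of type $(*)$, and $\CC=D(\BP^1)$. We prove
Theorem~\ref{t:main}(b). The roles of the idempotents are now reversed: $e_\Delta$ and
$\delta_y$ are algebras, and $e_{\neq}$ maps to the unit.

\ssec{Points have no parameters}

\begin{prop}\label{p:constant}
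For every field $K\supset E$ we have $Y_D(K)=Y_D(E)$.
\end{prop}

\begin{proof}
First let $R=K[\![s]\!]$, and let $x,y\in Y_D(R)$ agree at the closed point. Then $s$
acts invertibly on $a=(x,y)(e_{\neq})$. If $a\neq0$, then $a\to R$ is a non-zero map
$K(\!(s)\!)\to R$. There is no such map, so $x=y$.

\medskip

Now let $y\in Y_D(K)$. Choose a transcendence basis $(t_i)$ of $K$ over $E$, and let
$K'=K(c_i)$, where the $c_i$ are new variables. By Hensel's lemma, the assignment
$t_i\mapsto t_i+c_is$ extends to a homomorphism $\iota:K\to K'[\![s]\!]$ that reduces to
the inclusion modulo $s$. By the first paragraph, $\iota$ and the constant inclusion
give the same pullback of $y$. The fields $K$ and $\iota(K)$ are algebraically
independent over $E$. So the two pullbacks of $y$ to the fraction field of the domain
$K\otimes_EK$ are equal.

\medskip

Let $R'$ be obtained from $K\otimes_EK\otimes_EK$ by inverting the non-zero elements of
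the copies of $K\otimes_EK$ in the positions $(1,3)$ and $(2,3)$. Over $R'$, the three
pullbacks of $y$ coincide. The ring $R'$ is flat over the copy in the position $(1,2)$.
It is faithfully flat: for a residue field $K_1$ of this copy, $R'$ maps to the
fraction field of $K_1\otimes_EK$. So the two pullbacks of $y$ to $K\otimes_EK$ are
equal, and $y$ descends to $E$.
\end{proof}

Write $T(Y):=Y_D(E)$. By (P), these points are jointly conservative on $D(Y)$.

\ssec{The topology on the set of points}

\sssec{}
For a commutative algebra $A\in D(Y)$, let $\supp A=\{y\in T(Y):y(A)\neq0\}$. Finite
products of algebras give unions of supports, and arbitrary tensor products give
intersections. So the supports are the closed sets of a topology on $T(Y)$. Morphisms
of schemes induce continuous maps.

\medskip

For any map $f:\one\to M$, the set $\{y:y(f)\neq0\}$ is closed. It is the support of
the algebra $\on{Sym}(M)\otimes_{\on{Sym}(\one)}\one$.

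\medskip

Let $j:U\to Y$ be an open embedding. Then $T(U)$ is open in $T(Y)$, with complement
$\supp e_Z$. Its topology is the induced one. Indeed, any algebra in $D(U)$ is the
restriction of its image under the right adjoint of $j^\dagger$.

\begin{lem}\label{l:compact}
The spaces $T((\BP^1)^n)$ are quasi-compact.
\end{lem}

\begin{proof}
The unit of $\CC^{\otimes n}$ is compact by (C). If $\bigcap_i\supp A_i=\emptyset$,
then $\bigotimes_iA_i=0$ by (P). So the unit map of some finite tensor product is
already zero, and a finite intersection is empty.
\end{proof}

\sssec{}
Put $T=T(\BP^1)$, and fix $y\in T$. By Sect.~\ref{sss:delta}, the right adjoint of $y$
is $V\mapsto\delta_y\otimes V$, and $y(M)=\Gamma(\delta_y\otimes M)$.

\medskip

Choose a regular cardinal $\kappa$ such that $\CC$ is $\kappa$-compactly generated and
$\one$ is $\kappa$-compact. The exact functor $y$ is pro-representable on
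$\CC^\kappa$ by its category of elements. We may replace this category by its slice
over the element $1\in y(\one)$. Thus the indices are triples $(Q,q,\epsilon)$, where
$$Q\in\CC^\kappa,\qquad q:E\to y(Q),\qquad\epsilon:Q\to\one,\qquad y(\epsilon)(q)=1.$$
For every $M\in\CC$, we have a filtered colimit
\begin{equation}\label{e:pro}
y(M)=\colim_{(Q,q,\epsilon)}\CMaps(Q,M),
\end{equation}
since both sides preserve $\kappa$-filtered colimits in $M$. Pairing with $q$ gives a
map $y(Q^\vee)\to E$, that is, a map $Q^\vee\to\delta_y$.

\begin{lem}\label{l:approx}
The map $\colim Q^\vee\to\delta_y$ is an isomorphism.
\end{lem}

\begin{proof}
Let $\lambda:\Ind(\CC^\kappa)\to\CC$ be the colimit functor. Both $\lambda$ and
$\lambda\otimes\lambda$ are localizations. Let $X$ be the image of $e_\Delta$ under the
right adjoint of $\lambda\otimes\lambda$, so that $e_\Delta=(\lambda\otimes\lambda)(X)$.

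\medskip

The object $e_\Delta$ is the image of $\one$ under the right adjoint of the tensor
product functor $\CC\otimes\CC\to\CC$. So $X$ is the bimodule
$$(M,M')\mapsto\CMaps(M\otimes M',\one)=\CMaps(M',M^\vee).$$
By \eqref{e:pro}, the functor $y\circ\lambda$ is the colimit of the evaluations at the
objects $Q$. Therefore
$$\delta_y=(y\lambda\otimes\lambda)(X)=\colim\lambda\bigl(X(Q,-)\bigr)=\colim Q^\vee.$$
The structure maps are obtained from $q$ and the map $Q\boxtimes Q^\vee\to e_\Delta$
adjoint to evaluation. So they are the ones described above.
\end{proof}

\sssec{}
For an index $(Q,q,\epsilon)$, set $W(Q)=\{z\in T:z(\epsilon)\neq0\}$. This set
contains $y$. It is open, being the locus where $\one\to\on{Cone}(\epsilon)$ vanishes.

\begin{prop}\label{p:hausdorff}
The sets $W(Q)$ form a basis of neighborhoods of $y$. The space $T$ is Hausdorff.
\end{prop}

\begin{proof}
Let $A$ be a commutative algebra with $y(A)=0$. By \eqref{e:pro}, the composition
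$Q\to\one\to A$ is zero for some index. Then the unit of $z(A)$ vanishes for all
$z\in W(Q)$. So $W(Q)$ does not meet $\supp A$.

\medskip

Let $y'\neq y$. Then $y'(\delta_y)=0$. By Lemma~\ref{l:approx}, the map
$\epsilon^\vee:\one\to Q^\vee$ vanishes at $y'$ for some index. The locus where it
vanishes is open. It is disjoint from $W(Q)$, because $\epsilon$ is the composition of
$\epsilon^\vee\otimes\id_Q$ with evaluation.
\end{proof}

\ssec{The locally compact field}

\sssec{}
The map $T(\BP^1\times\BP^1)\to T\times T$ is a continuous bijection from a
quasi-compact space to a Hausdorff one. So it is a homeomorphism. Consequently, the
field $F:=\bR(E)=T(\BA^1)$ is an open subset of the compact Hausdorff space $T$, and its
addition, multiplication and inversion are continuous.

\medskip

A locally compact topological field is either discrete or a local field
\cite[Ch. I]{We}. If $F$ is discrete, then $0$ is isolated in $T$. So is $\infty$, by
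means of the automorphism $t\mapsto1/t$. Then $T$ is discrete, and $F$ is finite.

\medskip

In either case $T=\BP^1(F)$ as a topological space. It is compact, metrizable, and of
covering dimension at most $2$. Let $\tau:k\to F$ be the structure map.

\ssec{Godement objects}

\sssec{}
So far, a closed subset of $T$ is the support of some algebra. We need it to be the
support of an \emph{idempotent} algebra. To construct one, we will copy a Godement
resolution from $\Shv(T)$ to $\CC$.

\medskip

For a family $V=(V_z)_{z\in T}$ of objects of $\Vect$, put
$I(V)=\prod_z\delta_z\otimes V_z\in\CC$. We have
\begin{equation}\label{e:godement}
\CMaps(M,I(V))=\prod_z\CMaps(z(M),V_z).
\end{equation}
In particular, $\Gamma(I(V))=\prod_zV_z$.

\begin{prop}\label{p:germs}
The map $\Gamma(I(V))\to y(I(V))$ induces an isomorphism
$$\colim_{U\ni y}\,\prod_{z\in U}V_z\simeq y(I(V)),$$
where $U$ runs over the open neighborhoods of $y$.
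\end{prop}

\begin{proof}
After shifting $V$, it is enough to consider $H^0$. By \eqref{e:pro}, a section
$v=(v_z)$ vanishes in $y(I(V))$ if and only if $v\circ\epsilon=0$ for some index. By
\eqref{e:godement}, this means that $v_z=0$ for all $z\in W(Q)$. In view of
Proposition~\ref{p:hausdorff}, it remains to show that every class
$c\in H^0(y(I(V)))$ comes from a section.

\medskip

Write $c=y(s)(q)$ for a map $s:Q\to I(V)$. View $q$ as a map
$\one\to\delta_y\otimes Q$. By Lemma~\ref{l:approx} and (C), it lifts to
$\tilde q:\one\to P^\vee\otimes Q$ for some index $(P,p,\epsilon)$. Let $\phi:P\to Q$
be the map defined by $\tilde q$. Then $y(\phi)(p)=q$.

\medskip

Consider the map $\epsilon^\vee\otimes\tilde q:\one\to P^\vee\otimes P^\vee\otimes Q$,
and its transpose in the first two factors. They become equal in
$\delta_y\otimes\delta_y\otimes Q$, because $\delta_y$ is idempotent. By (C) again, we
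can replace $P$ by a later index and assume that they are equal. Then
$$\phi\otimes\epsilon=\epsilon\otimes\phi\quad\text{as maps }P\otimes P\to Q.$$

For $z\in W(P)$, choose $w_z\in H^0(z(P))$ with $z(\epsilon)(w_z)=1$. The last identity
shows that $z(\phi)$ is the composition of $z(\epsilon)$ with the vector
$z(\phi)(w_z)$. Let $v_z\in H^0(V_z)$ be the image of this vector under the
$z$-component of $s$. For $z\notin W(P)$, put $v_z=0$. Then
$$s\circ(\phi\otimes\epsilon)=v\circ(\epsilon\otimes\epsilon)
\quad\text{as maps }P\otimes P\to I(V).$$
Indeed, by \eqref{e:godement} this can be checked at each $z$. It holds on $W(P)$ by
the choice of $v_z$, and both sides vanish elsewhere. Applying $y$ and evaluating on
$p\otimes p$, we see that $c$ is the image of $v$.
\end{proof}

\begin{prop}\label{p:idempotents}
For every closed subset $Z\subset T$, there is a unique idempotent triangle
$a_{T-Z}\to\one\to b_Z$ in $\CC$ with $\supp b_Z=Z$.
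\end{prop}

\begin{proof}
Uniqueness follows from (P). For existence, consider families $V$ concentrated in
degree $0$. Let $J(V)$ be the sheaf $U\mapsto\prod_{z\in U}V_z$ on $T$. It satisfies the
analogs of \eqref{e:godement} and Proposition~\ref{p:germs} in $\Shv(T)$.

\medskip

It follows that both $\CMaps(I(V),I(V'))$ and $\CMaps(J(V),J(V'))$ are concentrated in
degree $0$. By taking global sections, both are identified with the same space of
linear maps $\prod V_z\to\prod V'_z$: those whose $z$-component depends only on the
germ at $z$, for each $z$. These identifications respect composition.

\medskip

So the objects $J(V)$ and $I(V)$ span equivalent DG categories, concentrated in degree
$0$. The equivalence extends to an exact functor $\Xi$ to $\CC$ from the thick
subcategory of $\Shv(T)$ generated by the $J(V)$. This functor is compatible with
global sections, with stalks, and with the maps from the former to the latter.

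\medskip

We claim that this thick subcategory contains every sheaf of vector spaces. An
injective sheaf is a retract of some $J(V)$, so it suffices to bound the injective
dimension. Open subsets of $T$ have no cohomology in degrees $>2$. Hence
$\on{Ext}^i(E_U/E_{U'},-)=0$ for $i>3$ and all open $U'\subset U$, where $E_U$ is the
extension by zero of the constant sheaf. The $E_U$ are generators, and their
subsheaves are the $E_{U'}$. By Baer's criterion, the injective dimension is at most
$3$.

\medskip

Let $E_Z$ be the constant sheaf on $Z$, and put $b_Z=\Xi(E_Z)$. The section $1$ of
$E_Z$ gives a map $\one\to b_Z$. It is an isomorphism at the points of $Z$, and $b_Z$
vanishes at the other points. Let $a_{T-Z}$ be its fiber. Then $a_{T-Z}\otimes b_Z=0$
by (P).
\end{proof}

\ssec{End of the proof}

\sssec{}
By (P), the assignment $U\mapsto a_U$ takes finite intersections to tensor products,
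and unions to suprema in the poset of idempotents. By \cite{Ao1}, such an assignment
extends uniquely to a morphism in $\CAlg$,
$$\Phi:\Shv(T)\to\CC,\qquad\Phi(E_U)=a_U.$$
For the same reason, $y\circ\Phi$ is the stalk at $y$. In particular, $\Phi$ is
conservative.

\sssec{}
The right adjoint $\Phi^R$ takes $M$ to the sheaf $U\mapsto\CMaps(a_U,M)$. Let $U$ run
over the open neighborhoods of $y$, and $Z$ over the closed ones. In the diagram
$$\CMaps(a_U,M)\to\CMaps(a_U,b_Z\otimes M)\leftarrow\Gamma(b_Z\otimes M),$$
the first arrow is an isomorphism if $U\subset Z$, and the second one if $Z\subset U$.
By (P), we have $\colim_Zb_Z=\delta_y$. Passing to the colimit and using (C), we obtain
$$\Phi^R(M)_y\simeq\Gamma(\delta_y\otimes M)=y(M).$$
This is the map induced at $y$ by the counit $\Phi\Phi^R(M)\to M$. By (P), the counit
is an isomorphism. Since $\Phi$ is conservative, it is an equivalence.

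\sssec{}
The functor $\Phi$ takes the skyscraper at $\infty$ to $b_{\{\infty\}}=e_\infty$. So it
induces an equivalence $\Shv(F)\simeq D(\BA^1)$. Under this equivalence, the point
$y\in F=\bR(E)$ becomes the stalk at $y$. Lemma~\ref{l:compare} now gives
$\Shv_\tau\simeq D$. This proves Theorem~\ref{t:main}(b). \qed

\section{Uniqueness}

It remains to prove Theorem~\ref{t:main}(c), that is, to recover $\sigma$ and $F$ from
the theory.

\ssec{Crystals}

\sssec{}
We first note that a $G$-equivariant field endomorphism $\alpha$ of $\Omega$ is the
identity. Indeed, for transcendental $t$ the element $\alpha(t)$ is fixed by
$G_{E(t)}$. So $\alpha(t)=f(t)$ for a rational function $f$, which does not depend on
$t$. We have $f(s+t)=f(s)+f(t)$ and $f(st)=f(s)f(t)$ for independent $s,t$. Hence
$f(t)=t$.

\sssec{}
Let $D=\Crys_\sigma$. Taking fibers at the points of $\BA^1$ gives an equivariant
embedding of $k$-algebras $\Omega\to\bR(\Omega)$, where $k$ maps to $\Omega$ by
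$\sigma$. So $G$ acts non-trivially on $\bR(\Omega)$, and Theorem~\ref{t:field}
applies. By the previous paragraph, our embedding is the only equivariant isomorphism
$\Omega\simeq\bR(\Omega)$. Thus $\sigma$ is the map constructed from $D$ in
Sect.~\ref{sss:theta}.

\ssec{Sheaves}

\sssec{}
For $D=\Shv_\tau$, the action of $G$ on $\bR(\Omega)$ is trivial by
Proposition~\ref{p:constant}. So the two families are disjoint.

\medskip

Finally, the functor $X\mapsto\Shv(X)$, from locally compact Hausdorff spaces to
$\CAlg^{\on{op}}$, is fully faithful; see \cite[Sect. 1.2]{Ao1}. Hence the $k$-algebra
object $\Shv_\tau(\BA^1)$ determines the topological $k$-algebra $F$. \qed

\end{document}
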